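\documentclass[english,12pt]{smfart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\swapnumbers

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ov}{\overline}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{subsection}

\begin{document}

\title[Subgroup growth of the Grigorchuk group]
{The subgroup growth constant of the Grigorchuk group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first Grigorchuk group has $n^{(169/560+o(1))\log_2 n}$
subgroups of index at most $n$. We deduce this from a sharp inequality for
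the abelian quotients of its subgroups of finite index.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be the first Grigorchuk group \cite{Gr}. It is a finitely generated
infinite $2$-group of automorphisms of the binary rooted tree; its definition
is recalled in Section \ref{ss-G}. We denote by $s_n(G)$ the number of
subgroups of $G$ of index at most $n$. This is also the number of open
subgroups of index at most $n$ in the pro-$2$ completion of $G$. All
logarithms are to the base $2$.

In \cite{BS}, Barnea and Schlage-Puchta showed that $G$ has subgroup growth
of type $n^{\log n}$. By a theorem of Shalev \cite{Sh}, no slower type is
possible for a pro-$p$ group that is not $p$-adic analytic. The constants in
the upper and lower bounds of \cite{BS} do not match, so that the following
problem remained open.

\begin{problem}\label{prob}
Does $\log s_n(G)/(\log n)^2$ converge as $n\to\infty$? If so, what is the
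limit?
\end{problem}

The analogous problem for congruence subgroups of arithmetic groups in
characteristic zero, where the growth type is $n^{\log n/\log\log n}$, is the
subject of \cite{GLP} and \cite{LN}; see \cite{LS} for background. The normal
subgroups of $G$ were described by Bartholdi \cite{Ba}, but they form a
negligible part of all subgroups.

There are two difficulties. The usual lower bound counts the subspaces of one
elementary abelian section, while the usual upper bound counts chains of
maximal subgroups. These give different constants even if one knows exactly
how many generators a subgroup of given index can need. Moreover, that number
of generators was itself not known. The obvious candidates, the rigid
stabilizers of the levels of the tree, lead to the constant $9/40$, and they
turn out not to be extremal.

\medskip
In the present paper we solve Problem \ref{prob}. We prove in Theorem
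\ref{thm-growth} that
$$\lim_{n\to\infty}\frac{\log s_n(G)}{(\log n)^2}=\frac{169}{560}.$$
In the first part of the paper, we show that the leading exponent of $s_n(G)$
can be computed inside abelian sections of $G$ (Theorem \ref{thm-cont} and
Proposition \ref{prop-finite}). In the second part, we prove a sharp
inequality between the index of a subgroup and the order and rank of its
abelianization (Theorem \ref{thm-ab}). It implies that the largest rank of the
abelianization of a subgroup of index $2^k$ is $\frac{13}{7}k+O(1)$.

The first part builds on two known ideas. One, due to Sims \cite{Si}, is to
generate the derived subgroup of a $p$-group inside a subgroup with few
generators. The other, which goes back to Kleitman and Winston \cite{KW}, is
to use a few elements of an unknown object to confine it to a ``container''.
We also use a theorem of Detomi and Shumyatsky \cite{DS}. The second part is
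an induction on the levels of the tree, and requires no machine computation.

\section{Preliminaries}
\subsection{Notation}
We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$, and we denote by $H'$ the
derived subgroup of a group $H$. If $A$ is a finite abelian $2$-group, then
$\rk A$ is its minimal number of generators, and its {\em weight} is
$$\|A\|=7\log|A|+28\rk A.$$
Thus $\|\ZZ/2\|=35$ and $\|\ZZ/4\|=42$. The weight does not increase on
passing to a subgroup or a quotient, and $\|B\|\leq\|A\|+\|C\|$ for every
exact sequence $A\to B\to C\to 0$.

\subsection{The Grigorchuk group}\label{ss-G}
The vertices of the binary rooted tree are the finite words in $0$ and $1$. An
automorphism that fixes the vertices $0$ and $1$ is written as the pair
$(g_0,g_1)$ of its actions on the two subtrees, and we put
$\pi_j(g_0,g_1)=g_j$. The group $G$ is generated by the involution $a$ that
exchanges the two subtrees and by the involutions
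$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b)=bc.$$
Let $\St\leq G\times G$ be the stabilizer in $G$ of the first level. We put
$$r=ac,\quad s=ad,\quad x=(ab)^2=(r^{-1},r),\quad v=(x,1),\quad w=(1,x),$$
$$z=s^2=(b,b),\qquad y=r^4=(z,z).$$
The last equality follows from $r^2=(s^{-1},s)$.

Let $K$ be the normal closure of $x$ in $G$. For a vertex $u$, let $K(u)$ be
the copy of $K$ that acts on the subtree at $u$ and trivially elsewhere. Let
$K_n$ be the product of the $K(u)$ over the vertices of level $n$. We will use
the following standard facts \cite[Ch.~VIII]{dlH}.
\begin{itemize}
\item The group $K$ is generated by $x$, $v$ and $w$. It contains
$K_1=K\times K$, and $K/K_1$ is cyclic of order $4$, generated by $x$.
\item The group $\ov G=G/K$ is the direct product of $\langle b\rangle$, of
order $2$, and the dihedral group $\langle a,d\rangle$ of order $8$.
\item The group $G$ is a $2$-group, $\pi_j(\St)=G$, and every subgroup of
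finite index contains $K_n$ for some $n$.
\end{itemize}
We denote by $\ov P$ the image in $\ov G$ of a subgroup $P$, and we use the
same letters for elements of $G$ and for their images. In $\ov G$, the
elements $b$ and $z$ are central, $s=rb$, $r^2=s^2=z$, $c=ar$ and $a^d=az$.
In particular $x^2\equiv y$ modulo $K_1$. We put
$T=\langle y\rangle K_1$; this subgroup has index $2$ in $K$.

\subsection{The abelianization of $K$}
One computes that $x^a=x^b=x^{-1}$ and $x^d=w^{-1}x$. Hence $x^{ca}=xv$ and
$[v,x]=(v,1)$. The normal closure of $(v,1)$ in $G$ is $K_2$. Since
$[w,x^{-1}]=[v,x]^a$ and $[v,w]=1$, we recover the known equality $K'=K_2$.
Moreover $x^4=(y,y)\equiv v^2w^2$ modulo $K_2$. Thus, in additive notation,
$$K/K'=\langle x,v,w\mid 4v=4w=0,\ 4x=2v+2w\rangle,$$
both sides having order $64$. On this group $b$ acts as $-1$, and the images
of $(x,v,w)$ under $a$, $d$ and $z$ are, respectively,
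\begin{equation}\label{eq-action}
(-x,\,w,\,v),\qquad (x-w,\,v,\,-w),\qquad (x+v-w,\,-v,\,-w).
\end{equation}
From these formulas one reads off the coinvariants of $K/K'$ under a subgroup
$Q$ of $\ov G$. We will need the following cases.
\begin{equation}\label{eq-table}
\begin{array}{l|l|r}
Q&\text{coinvariants}&\text{weight}\\ \hline
1&\ZZ/8\times\ZZ/4\times\ZZ/2&126\\
\langle b\rangle&(\ZZ/2)^3&105\\
\langle bz\rangle&\ZZ/8\times\ZZ/4&91\\
\langle ab\rangle&(\ZZ/4)^2&84\\
\langle a\rangle,\ \langle z\rangle&\ZZ/4\times\ZZ/2&77\\
\langle a,z\rangle,\ \langle b,z\rangle&(\ZZ/2)^2&70\\
\langle r\rangle,\ \langle s\rangle,\ \langle c,z\rangle&\ZZ/4&42\\
\langle r,a\rangle,\ \langle r,b\rangle,\ \langle b,c,z\rangle&\ZZ/2&35
\end{array}
\end{equation}

Put $\Phi=K^2K'$. The elements $x$, $v$, $w$ form a basis of $K/\Phi$ over
$\FF_2$. Since the finite quotients of $K$ are $2$-groups, a subgroup $N$ of
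finite index in $K$ with $N\Phi=K$ is equal to $K$. We define homomorphisms
$\xi,\tau:K\to\FF_2$ by
$$\xi(x)=1,\quad \xi(v)=\xi(w)=0,\qquad \tau(x)=0,\quad \tau(v)=\tau(w)=1.$$
Then $\ker\xi=T$, and the image of $(k_0,k_1)\in K_1$ in $K/\Phi$ is
$\xi(k_0)v+\xi(k_1)w$. By \eqref{eq-action}, $\xi$ and $\tau|_T$ are invariant
under $G$, and $\tau$ is invariant under $\langle a,b,z\rangle K$.

\begin{lem}\label{lem-cyclic}
Let $N$ be a subgroup of finite index in $K$, normalized by a subgroup $P$ of
$G$. Assume that $\ov P$ contains $r$, or $s$, or both $c$ and $z$. Then $N=K$
or $N\leq T$.
\end{lem}
\begin{proof}
Suppose that the image of $N$ in $K/\Phi$ contains an element $g$ with
$\xi(g)=1$. For $p\in\{r,s\}$, the element $g^p-g$ is $v$ or $w$, and $p$
exchanges $v$ and $w$. We also have $g^c-g=w$ and $g^z-g=v+w$. In all cases
$N\Phi=K$.
\end{proof}

\subsection{Subgroups with many generators}
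Let $X$ be a finite set of vertices that is closed under taking prefixes.
There are $|X|+1$ minimal vertices outside $X$. We denote by $K_X$ the direct
product of the corresponding groups $K(u)$. It has index $4^{|X|}$ in $K$.

\begin{example}\label{ex-U}
The involution $y$ acts as $b$ on each of the four factors of $K_2$. Thus, by
\eqref{eq-table}, the group $U=K_2\rtimes\langle y\rangle$ has abelianization
$(\ZZ/2)^{13}$. It has index $32$ in $K$. For $m\geq1$, choose $X$ with
$|X|=m-1$, and replace each factor of $K_X$ by a copy of $U$. We obtain a
subgroup $U_m$ of $K$ such that
$$[G:U_m]=16\cdot4^{m-1}\cdot32^m=2^{7m+2},\qquad
U_m/U_m'\cong(\ZZ/2)^{13m}.$$
\end{example}

\section{Subgroups and abelian sections of finite $2$-groups}
The notation in this section is independent of that of Section \ref{ss-G}.

\subsection{Bilinear maps}
The second half of the following proof is a variant of an argument of Flanders
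\cite{Fl} on spaces of matrices of bounded rank.

\begin{lem}\label{lem-bil}
For every integer $h\geq1$ there is a constant $C_0$ with the following
property. Let $\beta:V\times V\to W$ be a bilinear map of finite-dimensional
$\FF_2$-vector spaces. Then at least one of the following holds.
\begin{enumerate}
\item There are $u_1,\ldots,u_h,u'_1,\ldots,u'_h$ in $V$ such that the $h^2$
vectors $\beta(u_i,u'_j)$ are linearly independent.
\item There is a subspace $V_0$ of codimension at most $C_0$ such that
$\beta(V_0,V_0)$ spans a space of dimension at most $C_0$.
\end{enumerate}
\end{lem}
\begin{proof}
By the rank of $u\in V$ we mean the rank of $\beta(u,\cdot)$. Put
$R_j=3^{h-j}(h^2+h)$. Let $j\leq h$ be maximal such that $V$ has a subspace $A$
of dimension $j$ whose non-zero elements have rank at least $R_j$.

Suppose that $j=h$. We take a basis $u_1,\ldots,u_h$ of $A$ and choose the
$u'_j$ one at a time. The values obtained so far span a space $W_0$ of
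dimension at most $h^2-h$. For each non-zero $u\in A$, the condition
$\beta(u,u')\in W_0$ defines a subspace of $V$ of codimension at least $2h$.
These $2^h-1$ subspaces do not cover $V$, and we choose the next vector outside
their union. This gives (1).

Suppose that $j<h$. By maximality, for every $u\in V$ there is $e(u)\in A$
such that $u-e(u)$ has rank less than $R_{j+1}$. Since $R_j=3R_{j+1}$, the
element $e(u)$ is unique and the map $e$ is linear. Its kernel $V_1$ has
codimension less than $h$. Let $u_0$ be an element of maximal rank $\rho$ in
$V_1$; then $\rho<R_0$. Choose bases in which $\beta(u_0,\cdot)$ has the matrix
$\left(\begin{smallmatrix}I_\rho&0\\0&0\end{smallmatrix}\right)$. The elements
$u\in V_1$ whose matrix has the form
$\left(\begin{smallmatrix}0&X_u\\Y_u&Z_u\end{smallmatrix}\right)$ form a
subspace $V_2$ of codimension at most $\rho^2$ in $V_1$. Since $u_0+u$ has rank
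at most $\rho$, we have $Z_u=Y_uX_u$ on $V_2$. By linearity,
$Y_uX_{\tilde u}=Y_{\tilde u}X_u$ for all $u,\tilde u\in V_2$.

Choose $u_1,\ldots,u_\rho\in V_2$ with
$\bigcap_i\ker Y_{u_i}=\bigcap_{u\in V_2}\ker Y_u$. Let $V_3$ be the subspace
$\bigcap_i\ker X_{u_i}$ of $\ker\beta(u_0,\cdot)$. It has codimension at most
$\rho+\rho^2$ in $V$. For $u\in V_2$ and $u'\in V_3$ we have
$Y_{u_i}X_uu'=Y_uX_{u_i}u'=0$ for all $i$, so that $Z_uu'=Y_uX_uu'=0$. Thus
$\beta(u,u')$ lies in the image of $\beta(u_0,\cdot)$, and $V_0=V_2\cap V_3$
satisfies (2).
\end{proof}

\subsection{Derived subgroups}
We recall a lemma used by Sims \cite{Si}; see also \cite{BNV}. Let $L$ be a
nilpotent group with lower central series $(\gamma_i)$, and let $S$ be a
subgroup such that $S'\gamma_3=L'$. Then $S'=L'$. Indeed, if $i\geq2$ and
$\gamma_i=\gamma_i(S)\gamma_{i+1}$, the three subgroups lemma gives, modulo
$\gamma_{i+2}$,
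$$\gamma_{i+1}=[[\gamma_{i-1}(S),S],L]\leq
[\gamma_2,\gamma_{i-1}(S)]\,[\gamma_i,S]\leq\gamma_{i+1}(S),$$
and one concludes by induction.

\begin{prop}\label{prop-derived}
For every $\varepsilon>0$ there is a constant $C_1$ such that, for all
$n\geq1$, every group $H$ of order dividing $2^n$ has subgroups $S\leq L$ with
the following properties: $[H:L]\leq2^{C_1}$, $S'=L'$, and $S$ is generated by
at most $\varepsilon n+C_1$ elements.
\end{prop}
\begin{proof}
Fix $h\geq4/\varepsilon$. For a subgroup $L$ of $H$, put $V=L/L^2L'$ and
$W=L'/(L')^2[L',L]$. The commutator induces a bilinear map
$\beta:V\times V\to W$ whose values span $W$. Starting from $W_0=0$, we apply
Lemma \ref{lem-bil} to the induced map to $W/W_0$. As long as (1) holds, we add
the $h^2$ values that it provides to $W_0$. When this process stops, (2) holds
modulo $W_0$ for some $V_0$, and $W_0$ is spanned by values of $\beta$ on a set
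of at most $2n/h$ vectors.

If $\dim W/W_0\leq n/h+C_0$, then $W$ is spanned by values of $\beta$ on a set
of at most $4n/h+2C_0$ vectors. Lifts of these vectors generate a subgroup $S$
with $S'[L',L]=L'$, and hence with $S'=L'$.

Otherwise, let $L_1$ be the inverse image of $V_0$ in $L$. Then
$[L:L_1]\leq2^{C_0}$, and the image of $L_1'$ in $W$ has codimension at least
$n/h$, so that $|L_1'|\leq2^{-n/h}|L'|$. We replace $L$ by $L_1$ and start
again. If we begin with $L=H$, this can happen at most $h$ times.
\end{proof}

\subsection{Containers}
We will use the following theorem of Detomi and Shumyatsky \cite{DS}. Let $A$
be a subgroup of a finite group $Z$, and assume that a random element of $A$
commutes with a random element of $Z$ with probability at least $\eta>0$. Then
there are a normal subgroup $Y$ of $Z$ and a subgroup $B$ of $A$ such that
$[Z:Y]$, $[A:B]$ and $|[Y,B]|$ are bounded in terms of $\eta$ only.

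We also note that, in a group of order dividing $2^n$, and for an integer
$C\geq0$, a given subgroup has at most $2^{Cn}$ subgroups of index at most
$2^C$. It is contained with index at most $2^C$ in at most $2^{Cn}$ subgroups.

\begin{theorem}\label{thm-cont}
For every $\varepsilon>0$ there is an integer $C$ with the following property.
Every group $\Gamma$ of order dividing $2^n$ has a family $\mathcal M$ of at
most $2^{2\varepsilon n^2+Cn}$ subgroups such that, for every $H\leq\Gamma$,
there is $M\in\mathcal M$ with
$$[H:H\cap M]\leq2^C\qquad\text{and}\qquad[M':H\cap M']\leq2^C.$$
\end{theorem}
\begin{proof}
Given $H$, choose $S$ and $L$ as in Proposition \ref{prop-derived}, and put
$N=S'=L'$. Then $A=L/N$ is an abelian subgroup of $N_\Gamma(N)/N$. Start with
$Z=N_\Gamma(N)/N$. As long as some element of $A$ has more than
$2^{1/\varepsilon}$ conjugates in $Z$, replace $Z$ by the centralizer of this
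element in $Z$. This happens at most $\varepsilon n$ times, and $Z$ always
contains $A$.

For the final group $Z$, we can apply the theorem of Detomi and Shumyatsky with
$\eta=2^{-1/\varepsilon}$. The group $D=[Y,B]$ is normal in $Y$. Let $M$ be the
inverse image in $N_\Gamma(N)$ of the center of $Y/D$. Since $M/N$ contains
$B\cap Y$, the index $[H:H\cap M]$ is bounded in terms of $\varepsilon$. Since
$M'N/N\leq D$ and $N\leq H$, so is $[M':H\cap M']$.

It remains to count the groups $M$ that arise. The pair $(N,Z)$ is determined
by at most $2\varepsilon n+C_1$ elements of $\Gamma$. Given this pair, there are
$2^{O_\varepsilon(n)}$ choices for $Y$, which has bounded index in $Z$, and for
$D$, which has bounded order.
\end{proof}

\section{Subgroup growth and abelian quotients}
\subsection{Reduction to finite groups}\label{ss-finite}
We return to the Grigorchuk group. For a subgroup $N$ of finite index in $K$,
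we put
$$\delta(N)=\log[K:N],\qquad i(N)=\log[K:NK_1]\in\{0,1,2\},$$
$$N^-=N\cap K_1,\qquad N_0=\pi_0(N^-),\qquad N_1=\pi_1(N\cap(1\times K)).$$
The symbols $K_n$ keep their earlier meaning. The groups $N_0$ and $N_1$ have
finite index in $K$, and
\begin{equation}\label{eq-delta}
\delta(N)=i(N)+\delta(N_0)+\delta(N_1).
\end{equation}
If $N$ contains $K_n$ with $n\geq1$, then $N_0$ and $N_1$ contain $K_{n-1}$.

\begin{prop}\label{prop-finite}
Let $H$ be a subgroup of index at most $2^k$ in $K$. Then $H$ has a normal
subgroup of the form $K_X$ with $|X|\leq16k+3$.
\end{prop}
\begin{proof}
Iterating the operations $N\mapsto N_0$ and $N\mapsto N_1$, we obtain a
subgroup $H_u$ of $K$ for every vertex $u$. By \eqref{eq-delta}, we have
$\sum_ui(H_u)\leq k$. If $i(H_u)=i(H_{u0})=i(H_{u1})=0$, then $H_u\Phi=K$, so
that $H_u=K$. Therefore $H_u\neq K$ for at most $2k$ vertices $u$.

By construction, every element of $H_u$ is induced on the subtree at $u$ by an
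element of $H$ that fixes $u$ and acts trivially on the subtrees to the left of
$u$. Exchanging the roles of $0$ and $1$, we obtain subgroups $H^u$ with the
same properties, with right instead of left. If $H_u=H^u=K$, then by taking
commutators we find that $H$ contains $K(u)'$. Since $K'=K_2$, it contains
$K(u')$ for the four grandchildren $u'$ of $u$.

It follows that the set $X$ of vertices $u$ with $K(u)\not\leq H$ has at most
$3+4\cdot4k$ elements. It is closed under taking prefixes and invariant under
$H$, so that $K_X$ is a normal subgroup of $H$.
\end{proof}

\subsection{Subgroups of abelian groups}
From now on, we put $\gamma=169/560$.

\begin{lem}\label{lem-abelian}
Let $A$ be a finite abelian $2$-group, and let $\omega>0$ be a real number such
that $\|A\|\leq65\omega$. Then $A$ has at most $8^m\,2^{\gamma(\omega+m)^2}$
subgroups of index $2^m$.
\end{lem}
\begin{proof}
By duality, we may count the subgroups $B$ of order $2^m$ instead. Put
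$\lambda_j=\rk(2^{j-1}A)$ and $\mu_j=\rk(2^{j-1}B)$. Then $(\mu_j)$ is one of
the at most $2^m$ partitions of $m$. By Birkhoff's formula \cite{Bi,Bu}, the
number of subgroups with given $(\mu_j)$ is
$$\prod_j2^{\mu_{j+1}(\lambda_j-\mu_j)}
\binom{\lambda_j-\mu_{j+1}}{\mu_j-\mu_{j+1}}_2
\leq4^m\,2^{\sum_j\mu_j(\lambda_j-\mu_j)}.$$
It is thus enough to prove that
$\sum_j\mu_j(\lambda_j-\mu_j)\leq\gamma(\omega+m)^2$. We do this for
non-negative real numbers $\mu_j$ with sum $m$ and
$\lambda_1\geq\lambda_2\geq\cdots\geq0$. By homogeneity, we may assume that
$\omega=7$, so that the hypothesis reads $4\lambda_1+\sum_j\lambda_j\leq65$.

Put $\theta=169/27$ and $f(\lambda)=\max(\lambda-\theta,0)^2$. We claim that
$$\textstyle\sum_jf(\lambda_j)\leq f(13)=(182/27)^2.$$
This is clear if $\lambda_1\leq\theta$. If $\theta<\lambda_1\leq65/6$, then,
since $f(\lambda)/\lambda$ is non-decreasing, the sum is at most
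$f(\lambda_1)(65-4\lambda_1)/\lambda_1$. On this interval, the logarithmic
derivative of the latter expression is at least
$2/(\lambda_1-\theta)-3/\lambda_1>0$. So the sum is at most
$2f(65/6)=2(247/54)^2<f(13)$. If $65/6\leq\lambda_1\leq13$, the sum is at most
$f(\lambda_1)+f(65-5\lambda_1)$, because $f$ is superadditive. This is a convex
function of $\lambda_1$, with values $2f(65/6)$ and $f(13)$ at the endpoints.
The claim follows.

Since $\mu(\lambda-\mu)\leq\theta\mu+f(\lambda)/4$ for $\mu\geq0$, we obtain
$$\sum_j\mu_j(\lambda_j-\mu_j)\leq\theta m+\Big(\frac{91}{27}\Big)^2
=\gamma(7+m)^2-\gamma\Big(m-\frac{91}{27}\Big)^2,$$
which concludes the proof.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{thm-ab}
For every subgroup $M$ of finite index in $K$, we have
$$7\log|M/M'|+28\rk(M/M')\leq65\,(\log[K:M]+2).$$
\end{theorem}

Equality holds for all the groups $U_m$ of Example \ref{ex-U}. The proof of
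Theorem \ref{thm-ab} occupies Section \ref{sec-ab}. We first derive its
consequences.

\begin{theorem}\label{thm-growth}
The first Grigorchuk group $G$ satisfies
$$\lim_{n\to\infty}\frac{\log s_n(G)}{(\log n)^2}=\frac{169}{560}.$$
\end{theorem}
\begin{proof}
For $l\geq1$, the abelianization $(\ZZ/2)^{351l}$ of $U_{27l}$ has at least
$2^{91l\cdot260l}$ subspaces of codimension $91l$. They give subgroups of index
$2^{280l+2}$ in $G$. Since $91\cdot260=\gamma\cdot280^2$ and $s_n(G)$ is
non-decreasing, the lower limit is at least $\gamma$.

For the upper bound, we count the subgroups $H$ of index at most $2^k$. Such a
subgroup is generated by $H\cap K$ and at most four cosets of $H\cap K$. At the
cost of a factor $2^{4(k+4)}$, we may thus assume that $H\leq K$. There are
$2^{O(k)}$ possibilities for the rooted subtree $X$ in Proposition
\ref{prop-finite}, so we may fix it. Then $H/K_X$ is a subgroup of
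$\Gamma=N_K(K_X)/K_X$, whose order divides $2^{32k+6}$.

Fix $\varepsilon>0$ and apply Theorem \ref{thm-cont} to $\Gamma$. Let $M\leq K$
be the inverse image of the member of $\mathcal M$ attached to $H/K_X$, and put
$H^*=(H\cap M)M'$. The group $H\cap M$ contains $K_X$ and has index at most
$2^C$ in both $H$ and $H^*$. Thus $[K:H^*]\leq2^{k+C}$, and each $H^*$ arises
from $2^{O_\varepsilon(k)}$ groups $H$. By Theorem \ref{thm-ab}, we can apply
Lemma \ref{lem-abelian} to $M/M'$ with $\omega=\delta(M)+2$. For given $M$, this
leaves at most $2^{\gamma(k+C+2)^2+O_\varepsilon(k)}$ possibilities for $H^*$.
Summing over $\mathcal M$, we find
$$\log s_{2^k}(G)\leq\gamma k^2+2\varepsilon(32k+6)^2+O_\varepsilon(k).$$
Since $\varepsilon$ is arbitrary, the result follows.
\end{proof}

\begin{cor}
The maximum of $\rk(H/H')$ over the subgroups $H$ of index $2^k$ in $G$ is
$\frac{13}{7}k+O(1)$. Equivalently, this is the largest number of generators
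needed by an open subgroup of index $2^k$ in the pro-$2$ completion of $G$.
\end{cor}
\begin{proof}
Since $\|A\|\geq35\rk A$, Theorem \ref{thm-ab} applied to $H\cap K$ gives
$\rk(H/H')\leq\frac{13}{7}(k+2)+4$. For the lower bound, take a subgroup of
index at most $2^6$ in a suitable $U_m$ that contains $U_m'$.
\end{proof}

\section{An inequality for abelian quotients}\label{sec-ab}
To prove Theorem \ref{thm-ab} by induction, we need to bound the coinvariants
of a subgroup $N$ of $K$ under a larger group $P$. The bound will depend on the
image of $P$ in $\ov G$.

\subsection{The recursion}
A {\em pair} $(N,P)$ consists of a subgroup $P$ of $G$ and a normal subgroup
$N$ of $P$ that is contained in $K$ with finite index. If $(L,P)$ and $(R,P)$
are pairs with $R\leq L$, we call $(L,R,P)$ a {\em triple}. We write
$\|N\|_P=\|N/[N,P]\|$ and $\|L/R\|_P=\|L/R[L,P]\|$, and we define
\begin{align*}
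E(N,P)&=\|N\|_P-65\,\delta(N),\\
F(L,R,P)&=\|L/R\|_P+\|R\|_P-65\,(\delta(L)+\delta(R)).
\end{align*}
Clearly $F(L,R,P)\leq E(L,P)+E(R,P)$. Both $E$ and $F$ are invariant under
conjugation in $G$. They can only increase if we replace $P$ by a subgroup that
still contains $N$, resp.~$L$. The values $E(K,P)=F(K,K,P)$ are bounded by
\eqref{eq-table}.

We keep the notation of Section \ref{ss-finite}, and we put
$$P_j=\pi_j(P\cap\St),\qquad t(N,P)=\|N\|_P-\|N^-\|_P.$$
Then $(N_j,P_j)$ is a pair for $j=0,1$. We will use repeatedly that both groups
$\ov P_j$ contain $r$ if $i(N)=0$, and contain $z$ if $i(N)=1$. All inductions
below are on the least $n$ such that $K_n\leq N$, resp.~$K_n\leq R$.

\begin{lem}\label{lem-rec}
\begin{enumerate}
\item If $P\leq\St$, then
\begin{align*}
E(N,P)&\leq t(N,P)-65\,i(N)+E(N_0,P_0)+E(N_1,P_1),\\
F(L,R,P)&\leq e+F(L_0,R_0,P_0)+F(L_1,R_1,P_1),
\end{align*}
where $e=\|LK_1/RK_1\|+t(R,P)-65\,(i(L)+i(R))$.
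\item If $P\not\leq\St$, put $R=\pi_0(N\cap(K\times1))$. Then $R$ is conjugate
to $N_1$ in $G$, $(N_0,R,P_0)$ is a triple, and
$$E(N,P)\leq t(N,P)-65\,i(N)+F(N_0,R,P_0).$$
\end{enumerate}
\end{lem}
\begin{proof}
(1) The filtration $1\times K\leq K_1\leq K$ is invariant under $P$. It induces
a filtration of $N^-$ with quotients $N_1$ and $N_0$, and a filtration of $L/R$
with quotients $L_1/R_1$, $L_0/R_0$ and $LK_1/RK_1$. Now we use the
subadditivity of the weight and \eqref{eq-delta}.

(2) An element of $P\setminus\St$ conjugates $R\times1$ onto $1\times N_1$. So
these two groups have the same image in $N^-/[N^-,P]$. This image is a quotient
of $R/[R,P_0]$, and the cokernel is a quotient of $N_0/R[N_0,P_0]$. We conclude
by \eqref{eq-delta}.
\end{proof}

To bound $t$, we use the following remark. Let $\chi:N^-\to\FF_2^m$ be a
$P$-invariant homomorphism that is surjective on $N^-\cap[N,P]$. In passing from
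$N^-/[N^-,P]$ to its image in $N/[N,P]$, the rank and the logarithm of the order
both drop by at least $m$. Therefore
\begin{equation}\label{eq-chi}
t(N,P)\leq\|N/N^-\|_P-35m.
\end{equation}

\begin{lem}\label{lem-t}
Let $(N,P)$ be a pair, and write $t=t(N,P)$ and $i=i(N)$. Then $t\leq42$, $35$,
$0$ for $i=0$, $1$, $2$, respectively. Moreover:
\begin{enumerate}
\item if $i=0$ and $\ov P$ contains $a$, $b$ or $bz$, then $t\leq35$;
\item if $i=0$, $z\in\ov P$, and either $P\leq\St$ or $N\neq K$, then $t\leq7$;
\item if $i=1$, $P\leq\St$, and one of the groups $\ov P_j$ is contained in
$\langle a,b,z\rangle$ but not in $\langle a,z\rangle$, then $t\leq0$;
\item if $i=1$ and $P=\langle N,p\rangle$ with $p\in sK_1$, then $t\leq0$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $N/N^-$ is cyclic of order $2^{2-i}$. Choose $g\in N$ that generates
it. The first assertion follows from \eqref{eq-chi} with $m=0$. So does (1),
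because $a$, $b$ and $bz$ invert $K/K_1$. In the other cases, we apply
\eqref{eq-chi} with $m=1$.

(2) For $p\in P\cap zK$, the element $[g,p]$ lies in $N^-$ and maps to $v+w$ in
$K/\Phi$. We take $\chi=\xi\pi_0$, which is invariant under $\St$. If $N\neq K$,
the image of $N^-$ in $K/\Phi$ must be $\{0,v+w\}$. Then $\xi\pi_0=\xi\pi_1$ on
$N^-$, so that $\chi$ is invariant under all of $P$.

(3) We take $\chi=\tau\pi_j$. For $k\in K$ and $h\in\langle a,b,z\rangle K$, we
have $\tau([zk,h])=\tau([z,h])$, and this is a homomorphism in $h$. It vanishes
on $\langle a,z\rangle K$, but not at $b$, since $[z,b]=v^{-1}$. As
$\pi_j(g)\in zK$, there is $p\in P$ with $\chi([g,p])=1$.

(4) The homomorphism $\chi=\tau\pi_0+\tau\pi_1$ on $K_1$ is invariant under $a$,
$d$ and $T$, and hence under $P$. Since $g\in yK_1$, we have
$\chi([g,p])=\chi([y,s])=\chi(1,[z,b])=1$.
\end{proof}

\subsection{Normal subgroups of groups containing $K$}

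\begin{prop}\label{prop-A}
Let $(N,P)$ be a pair with $N\neq K$. Assume that $K\leq P$ and that $\ov P$
contains $r$ or $s$. Then $E(N,P)\leq10$. If $i(N)=2$, then $E(N,P)\leq-60$.
\end{prop}
\begin{proof}
The group $P$ contains $K_1$, $x$ and $z$, so that $P_0$ contains $K$, $r$ and
$b$. Let $R$ be as in Lemma \ref{lem-rec}(2). For $S\in\{N_0,R\}$, we have
$E(S,P_0)\leq35$ if $S=K$, and $E(S,P_0)\leq10$ otherwise, by induction. By
Lemma \ref{lem-cyclic}, $i(N)\neq0$. If $i(N)=2$, we get $E(N,P)\leq-130+70$.

Let $i(N)=1$. If $N_0\neq K$, then $E(N,P)\leq-30+20$. If $R=K$, then
$E(N,P)\leq-30+35$. There remains the case $R\neq N_0=K$. Here $\delta(N)\geq2$,
and $R\leq T$ by Lemma \ref{lem-cyclic}. Moreover $\pi_0(N)=\langle z\rangle K$.
Thus $[N,P]$ contains $[N,K\times1]=J\times1$, where $J=[\langle z\rangle K,K]$.
By \eqref{eq-action}, we have $T/J\cong(\ZZ/2)^2$. The filtration in the proof
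of Lemma \ref{lem-rec}(2) now gives
$$\|N\|_P\leq\|N/N^-\|+\|K/R\|_{P_0}+\|R/J\|\leq35+35+70,$$
so that $E(N,P)\leq140-130$.
\end{proof}

\subsection{Triples}
An element of $zK$ lies in $zx^mK_1$ for some $m$, and its image in
$\ov G\times\ov G$ is then $(br^{-m},br^m)$. We call it an {\em even} or an
{\em odd lift} of $z$, according to the parity of $m$. Both components of an
even lift are equal to $b$, or both to $bz$. The components of an odd lift are
$s$ and $s^{-1}$, in some order. The square of an element of $rK$ lies in
$r^2T$, so it is an odd lift of $z$.

\begin{prop}\label{prop-B}
For every triple $(L,R,P)$, we have $F(L,R,P)\leq132$. This bound improves to
$97$ if $z\in\ov P$, to $64$ if $s\in\ov P$, and to $45$ if $r\in\ov P$.
\end{prop}
\begin{proof}
Write $F=F(L,R,P)$. By \eqref{eq-table}, we may assume that $R\neq K$.

First, suppose that $L=K$ and that $\ov P$ contains $r$ or $s$. By Proposition
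\ref{prop-A}, we have $F=\|K/R\|_P+E(R,P)\leq42+10$. If $r\in\ov P$, then
$[K,P]$ contains $K_1$. In that case $F\leq35+10$ if $i(R)=1$, and
$F\leq42-60$ if $i(R)=2$, while $i(R)=0$ is excluded by Lemma
\ref{lem-cyclic}.

By Lemma \ref{lem-cyclic}, we may now assume that $i(L)\neq0$ whenever $\ov P$
contains $r$ or $s$. We apply Lemma \ref{lem-rec}(1) to $P\cap\St$, together
with the induction hypothesis. Lemma \ref{lem-t} gives the following bounds for
the constant $e$.
$$\begin{array}{c|cccccc}
(i(L),i(R))&(0,0)&(0,1)&(0,2)&(1,1)&(1,2)&(2,2)\\ \hline
e\leq&42&5&-88&-95&-160&-260
\end{array}$$

If $i(L)=2$, then $F\leq-260+2\cdot132=4$.

If $i(L)=0$, then $F\leq e+2\cdot45\leq132$. If moreover $z\in\ov P$, then
$e\leq7$ by Lemma \ref{lem-t}(2), so that $F\leq97$.

If $i(L)=1$, then $F\leq e+2\cdot97$. This is at most $99$, and at most $34$ if
$i(R)=2$. So we may assume that $i(R)=1$ and that $P$ contains a lift $p$ of
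$z$, which we take to be odd if $r\in\ov P$. If $p$ is odd, then
$F\leq-95+2\cdot64=33$. If $p$ is even, we replace $P$ by $\langle L,p\rangle$.
Then $\ov P_j=\langle b,z\rangle$, and Lemma \ref{lem-t}(3) gives
$F\leq-130+2\cdot97=64$.
\end{proof}

\subsection{Groups that move the first level}

\begin{prop}\label{prop-C}
Let $(N,P)$ be a pair. If $\ov P$ contains a conjugate of one of the groups $Q$
below, then $E(N,P)$ satisfies the corresponding bound.
$$\begin{array}{c|ccccc}
Q&\langle ab\rangle&\langle a\rangle&\langle a,z\rangle&
\langle r\rangle,\ \langle s\rangle&\langle r,a\rangle,\ \langle r,b\rangle\\
\hline
E(N,P)\leq&87&80&70&42&35
\end{array}$$
\end{prop}
\begin{proof}
We may assume that $Q\leq\ov P$ and, by \eqref{eq-table}, that $N\neq K$. We
apply Lemma \ref{lem-rec}(2) and Proposition \ref{prop-B}, and we write
$E=E(N,P)$.

If $i(N)=2$, then $E\leq-130+132=2$.

If $i(N)=0$, then $\ov P$ contains neither $r$ nor $s$, by Lemma
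\ref{lem-cyclic}. We have $E\leq t(N,P)+45$. By Lemma \ref{lem-t}, this is at
most $87$ in general, at most $80$ if $a\in\ov P$, and at most $52$ if
$z\in\ov P$.

If $i(N)=1$, then $E\leq-30+97=67$. If $r\in\ov P$, then $P$ contains an odd
lift of $z$, so that $E\leq-30+64=34$. Finally, let $s\in\ov P$. Modulo $K_1$,
conjugation by $x$ sends $x^ms$ to $x^{m-2}s$, and conjugation by $b$ sends it
to $x^{-m-1}s$. We may therefore assume that $P$ contains an element $p$ of
$sK_1$, and then that $P=\langle N,p\rangle$. Now Lemma \ref{lem-t}(4) gives
$E\leq-65+97=32$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-ab}}
Theorem \ref{thm-ab} says that $E(M,M)\leq130$. This is a special case of the
first entry of the following proposition.

\begin{prop}\label{prop-D}
Let $(N,P)$ be a pair. If $\ov P$ contains one of the groups $Q$ below, then
$E(N,P)$ satisfies the corresponding bound.
$$\begin{array}{c|cccccc}
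Q&1&\langle b\rangle,\ \langle bz\rangle&\langle z\rangle&\langle b,z\rangle&
\langle c,z\rangle&\langle b,c,z\rangle\\ \hline
E(N,P)\leq&130&105&80&70&60&55
\end{array}$$
\end{prop}
\begin{proof}
We prove all the bounds by a simultaneous induction. By \eqref{eq-table}, we may
assume that $N\neq K$. Shrinking $P$, we may assume that $\ov P=Q$, so that
$P\leq\St$. Write $E=E(N,P)$, $t=t(N,P)$ and $i=i(N)$. Each estimate below is an
instance of
$$E\leq(t-65i)+E(N_0,P_0)+E(N_1,P_1),$$
where the last two terms are bounded by Proposition \ref{prop-C} or by the
induction hypothesis, unless stated otherwise.

\medskip
{\em Case 1: $Q=1$.} For $i=0$, $1$, $2$, we get the bounds $42+42+42$,
$-30+80+80$ and $-130+130+130$. All of them are at most $130$.

\medskip
{\em Case 2: $i=0$ and $Q$ contains $z$ or $bz$.} Choose $g\in N\setminus T$.
The group $N^-$ contains an element that maps to $v+w$ in $K/\Phi$, namely
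$[g,p]$ with $p\in P\cap zK$, or $gg^p$ with $p\in P\cap bzK$. So neither
projection of $N^-$ is contained in $T$, and both are equal to $K$ by Lemma
\ref{lem-cyclic}. Hence $N_0=K$, $N_1\neq K$ and $K\leq P_1$. By Proposition
\ref{prop-A}, we have $E(N_1,P_1)\leq10$. If $bz\in Q$, we find
$E\leq35+42+10=87$. If $z\in Q$, then $\ov P_0$ contains $r$ and $b$, and Lemma
\ref{lem-t}(2) gives $E\leq7+35+10=52$.

\medskip
{\em Case 3: $Q=\langle b\rangle$ or $Q=\langle bz\rangle$.} Put $h=a$,
resp.~$h=ab$. Choose $p\in P\setminus K$. Its image in $\ov G\times\ov G$ has
the form $(hr^{-m},hr^{m+1})$. Thus one of its components is $h$ or $hz$, and is
conjugate to $h$; the other one is $hr$ or $hrz$.

If $i=2$, then $E\leq-130+87+130=87$. If $i=0$, we may assume that
$Q=\langle b\rangle$, by Case 2. Then both $\ov P_j$ contain $r$ and $a$, and
Lemma \ref{lem-t}(1) gives $E\leq35+35+35=105$.

Let $i=1$. If $Q=\langle b\rangle$, then one of the $\ov P_j$ contains
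$\langle a,z\rangle$ and the other one contains $\langle c,z\rangle$, so that
$E\leq-30+70+60=100$. If $Q=\langle bz\rangle$, we replace $P$ by
$\langle N,p\rangle$. Then one of the $\ov P_j$ is $\langle ab,z\rangle$, and
Lemma \ref{lem-t}(3) gives $E\leq-65+80+80=95$.

\medskip
In the remaining cases, we have $z\in Q$ and $i\geq1$. Let $p\in P$ be a lift of
$z$. If $p$ is odd, then $E\leq-30+42+42=54$, which suffices. So we assume from
now on that $p$ is even. Then each $\ov P_j$ contains $b$ or $bz$.

\medskip
{\em Case 4: $Q=\langle z\rangle$.} If $i=2$, then $E\leq-130+105+105=80$. If
$i=1$, we replace $P$ by $\langle N,p\rangle$. Then
$\ov P_j=\langle b,z\rangle$, and Lemma \ref{lem-t}(3) gives
$E\leq-65+70+70=75$.

\medskip
{\em Case 5: $Q$ is $\langle b,z\rangle$, $\langle c,z\rangle$ or
$\langle b,c,z\rangle$.} Choose $q\in P$ in $bK$ or in $cK$. Modulo
$\langle b,z\rangle\times\langle b,z\rangle$, its image in $\ov G\times\ov G$ is
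$(a,c)$ or $(c,a)$. Conjugation by $a$ preserves $Q$ and the even lifts of $z$,
so we may assume that this image is $(c,a)$. Then $\ov P_1$ contains $a$ or
$az$. If $i=2$, we get $E\leq-130+105+80=55$.

Let $i=1$. Then $\ov P_0$ contains $\langle b,c,z\rangle$ and $\ov P_1$ contains
$\langle a,b,z\rangle$. These inclusions become equalities if we replace $P$ by
$\langle N,p,q\rangle$. Thus Lemma \ref{lem-t}(3) gives $E\leq-65+55+70=60$.
This suffices unless $Q=\langle b,c,z\rangle$.

In that last case, we go back to the original group $P$. It also contains an
element $q'$ of $dK$, whose image has the form $(r^{-m},br^m)$. If $m$ is odd,
both $\ov P_j$ contain $r$ and $b$, so that $E\leq-30+35+35=40$. If $m$ is even,
we replace $P$ by $\langle N,p,q,q'\rangle$. Again
$\ov P_0=\langle b,c,z\rangle$ and $\ov P_1=\langle a,b,z\rangle$, so that
$t\leq0$. If $N_0=K$, then $E\leq-65+35+70=40$ by \eqref{eq-table}.

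Otherwise $N_0\leq T$, by Lemma \ref{lem-cyclic}. Since $\tau|_T$ is invariant
under $G$, the homomorphism
$$\chi=(\tau\pi_0,\tau\pi_1):N^-\to\FF_2^2$$
is then invariant under $P$. Choose $g\in N\setminus N^-$; its image in
$\ov G\times\ov G$ is $(z,z)$. The group $\langle g,p,q'\rangle$ contains
elements $p_0$ and $p_1$ with images $(b,1)$ and $(1,b)$. The computation in the
proof of Lemma \ref{lem-t}(3) shows that $\chi([g,p_0])=(1,0)$ and
$\chi([g,p_1])=(0,1)$. By \eqref{eq-chi}, we have $t\leq-35$, and therefore
$$E\leq-100+55+70=25.$$
This completes the induction, and with it the proof of Theorem \ref{thm-ab}.
\end{proof}

\end{document}
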